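\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\fF}{\mathfrak F}
\newcommand{\one}{\mathbf 1}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\re}{Re}

\title{Goldfeld's conjecture on the average analytic rank for the elliptic curves $y^2=x^3-dx$}
\author{Claude}
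\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E_d$ be the curve $y^2=x^3-dx$, with $d$ odd and fourth-power-free. Assuming the Riemann Hypothesis for the functions $L(s,E_d)$, David, Devin, Fazzari and Waxman proved that the average analytic rank of $E_d$ is at most $\frac{13}6$. Under the same hypothesis, we show that the average over $|d|\le D$ is $\frac12+O((\log D)^{-\delta})$. The Riemann Hypothesis may be replaced by a weak bound for any one positive moment of these $L$-functions. The main step is unconditional: the $2^\infty$-Selmer corank of $E_d$ exceeds $1$ for only $O(D(\log D)^{-3\delta})$ values of $d$. We prove this using Milnor invariants of primes, and we pass to analytic ranks by the $2$-converse theorem.
\end{abstract}

\maketitle

\section{Introduction}

For an elliptic curve $E$ over $\Q$, write $r(E)=\ord_{s=1}L(s,E)$ for the analytic rank, $W(E)$ for the root number, and $r_2(E)$ for the corank of the $2^\infty$-Selmer group. The functional equation forces $r(E)\ge\frac12(1-W(E))$. Goldfeld \cite{Go} conjectured that among the quadratic twists of a fixed curve nothing else matters on average, so that the average analytic rank is $\frac12$.

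Under the Generalized Riemann Hypothesis, Heath-Brown \cite{HB} bounded this average by $\frac32$. Smith \cite{Sm1,Sm2} proved that $r_2\le1$ for almost all quadratic twists. For the curves treated in \cite{Sm1}, the proportion of exceptions up to $D$ is at most $\exp(-c(\log\log\log D)^{1/2})$. Recent preprints of OpenAI \cite{OA1,OA2} add a converse theorem and an estimate for large ranks, and deduce Goldfeld's conjecture for quadratic twists.

The same average is expected for the quartic twists $E_d:y^2=x^3-dx$. The results above do not apply to them, since a quadratic twist class contains only $O(\sqrt D)$ of the curves with $|d|\le D$. Kane and Thorne \cite{KT} found the distribution of the Selmer groups of the $2$-isogeny of $E_d$. Castillo, de Faveri and Dunn \cite{CDD} obtained a positive proportion of non-vanishing when $d$ ranges over $\Z[i]$. For $d\in\Z$, David, Devin, Fazzari and Waxman \cite{DDFW} computed the one-level density for Fourier support in $(-\frac35,\frac35)$, assuming the Riemann Hypothesis for $L(s,E_d)$. They deduced the bound $\frac{13}6$ for the average analytic rank, and the bound $\frac32$ under a further conjecture on quartic Gauss sums. Here we determine the average.

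\subsection{Statement of the main results}

As in \cite{DDFW}, let $\cF$ be the set of odd fourth-power-free integers, let $\cF^\pm=\{d\in\cF:W(E_d)=\pm1\}$, and let $\cF^*$ be one of $\cF,\cF^+,\cF^-$. Put $r^*=\frac12,0,1$ in these three cases, and put
\[
\cF^*(D)=\cF^*\cap[-D,D],\qquad \delta=10^{-5}.
\]
We have not tried to optimize $\delta$.

\begin{theorem}\label{main}
Assume one of the following.
\begin{itemize}
\item[(R)] $L(s,E_d)$ satisfies the Riemann Hypothesis for all $d\in\cF^*$.
\item[(M)] There are $\kappa,C>0$ such that, for all $D\ge3$ and all real $t$,
\[
\sum_{d\in\cF^*(D)}|L(1+it,E_d)|^\kappa\ll D\,(1+|t|)^C\exp\big((\log D)^{\delta/2}\big).
\]
\end{itemize}
Let $w$ be a non-negative Schwartz function that is not identically zero, or the indicator function of a bounded interval of positive length. Then, as $D\to\infty$,
\[
\frac{\sum_{d\in\cF^*}r(E_d)\,w(d/D)}{\sum_{d\in\cF^*}w(d/D)}=r^*+O\big((\log D)^{-\delta}\big).
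\]
\end{theorem}

Hypothesis (R) is the one under which \cite[Theorem 1.1]{DDFW} gives $\frac{13}6$. Hypothesis (M) does not mention zeros, and it is expected to hold with a power of $\log D$ in place of the exponential. Theorem \ref{main} rests on the following unconditional estimate.

\begin{theorem}\label{selmer}
The number of fourth-power-free integers $d$ with $|d|\le D$ and $r_2(E_d)\ge2$ is $O(D(\log D)^{-3\delta})$.
\end{theorem}

The saving of a power of $\log D$ gives the error term in Theorem \ref{main}. Under (M), our proof needs it even for the main term. To pass from Selmer groups to $L$-functions we quote the $2$-converse theorem:
\begin{equation}\label{converse}
r_2(E_d)\le1\quad\Longrightarrow\quad r(E_d)=r_2(E_d).
\end{equation}
In corank $0$ this is a published theorem of Burungale and Tian \cite[Theorem 1.1]{BT}, valid for all CM curves over $\Q$. In corank $1$ it is \cite[Theorem 1.1]{OA1}, which covers all elliptic curves over $\Q$. For curves with CM by $\Z[i]$ it was stated earlier by Kriz \cite{Kr}. These last two references are preprints. Monsky \cite{Mon} proved that $(-1)^{r_2(E)}=W(E)$, so our results for $\cF^+$ use only the published case. Theorem \ref{selmer} uses neither case.

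\begin{corollary}\label{cor}
Without assuming \textup{(R)} or \textup{(M)}, we have
\[
r(E_d)=\operatorname{rank}E_d(\Q)=\tfrac12(1-W(E_d))
\]
for all but $O(D(\log D)^{-3\delta})$ integers $d\in\cF(D)$. Over $\cF^*(D)$, the average of $\operatorname{rank}E_d(\Q)$ is $r^*+O((\log D)^{-\delta})$, and the average of $r(E_d)$ is $O((\log D)^{1-3\delta})$.
\end{corollary}

\begin{remark}
We have not proved Theorem \ref{main} without any analytic hypothesis. With only the general bound $r(E_d)\ll\log D$, one would need $o(D/\log D)$ exceptions in Theorem \ref{selmer}. That would cover almost all prime $d$, whereas our method needs many prime factors. We also do not enlarge the support in the one-level density theorem of \cite{DDFW}.
\end{remark}

\subsection{Sketch of proof of Theorem \ref{selmer}}

A cocycle with values in the $2$-adic Tate module is determined by its values on generators of a pro-$2$ Galois group. The local conditions are linear equations in these values. They define a bilinear form $B_d$ over $\Q_2$, whose kernel is unusually large when $r_2(E_d)\ge2$.

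We lift all Frobenius elements to a free pro-$2$ group, independently of $d$. The Magnus expansion then writes $B_d$ as a $2$-adic series, and a term that involves many prime factors of $d$ is highly divisible by $2$. Let about $2k$ well-chosen prime factors vary. Modulo $2^k$, no term involves all of them. In the next binary digit of a suitable entry, the terms that involve all of them add up to a symmetrized Milnor invariant. If the lifts are chosen at random, this invariant does not correlate with products of functions of fewer primes. The digit is therefore equidistributed, even when $B_d\bmod2^k$ is prescribed. So the kernel shrinks at each step with probability at least about $\frac12$, and we can take $\gg\log\log D$ steps.

Several ideas here are Smith's \cite{Sm1}: working in product sets of twists, varying more primes for each higher pairing, and controlling that pairing by Frobenius elements in governing fields. The presentations of Galois groups go back to Koch \cite{Ko}. Milnor invariants of primes, and their use in higher R\'edei matrices, are due to Morishita \cite{Mor}. The repeated Cauchy--Schwarz argument is that of Babai, Nisan and Szegedy \cite{BNS}, and Ellenberg \cite{El} has noted an analogy between Smith's method and Gowers norms. The role of the random lifts is to make the invariants available for all tuples of primes, with no vanishing conditions on lower invariants. We use no result from \cite{Sm1,Sm2}.

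\subsection{Structure of the paper}

Section \ref{s:boxes} reduces the problem to generic elements of product sets. Section \ref{s:form} constructs $B_d$ and studies its kernels. Section \ref{s:main} proves the main results from two propositions, which are established in Sections \ref{s:milnor} and \ref{s:moment}. Section \ref{s:gauss} is independent of the rest. It shows that the conjecture used in \cite{DDFW} for the bound $\frac32$ is false as stated.

\section{Boxes and R\'edei matrices}\label{s:boxes}

Let $D$ be large, and put
\[
\LL=\log\log D,\qquad\eta=10^{-4},\qquad D_0=\exp(e^{\eta\LL}).
\]
We call a prime \emph{large} if it exceeds $D_0$. Partition $(D_0,\infty)$ into consecutive intervals $(T,T+Te^{-\LL}]$. By the prime number theorem, such an interval contains $\gg Te^{-2\LL}$ primes if $T\le2D$. A \emph{box} is a set
\[
\cB=\{d_0p_1\cdots p_n:\ p_j\in P_j\},
\]
where $d_0$ is a fourth-power-free integer with no large prime factor, and $P_1,\dots,P_n$ are the sets of primes in $n$ distinct intervals. Distinct boxes are disjoint. We identify $\cB$ with $\prod_jP_j$. Let $s$ be the number of odd primes dividing $d_0$, let $I=\{1,\dots,n\}$, and put
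\[
I_1=\{j:P_j\subset(\exp e^{\LL/8},\exp e^{\LL/4}]\},\qquad I_2=\{j:P_j\subset(\exp e^{3\LL/4},\infty)\}.
\]
The box is \emph{good} if it meets $[-D,D]$ and
\[
s\le2\eta\LL,\qquad n\le2\LL,\qquad|I_1|,|I_2|\ge\LL/10.
\]
A good box lies in $[-2D,2D]$.

Let $\cN\subset\Q^\times/\Q^{\times2}$ be generated by $-1$ and the primes dividing $2d_0$, so that $|\cN|=2^{s+2}$. Write $[\nu/p]\in\F_2$ for the additive Legendre symbol. For $d\in\cB$, define $\iota:\cN\to\F_2^I$ by $\iota(\nu)_j=[\nu/p_j]$, and put $t=\iota(-1)$. For $a\in\Z$, define a matrix $M_a$ and a subspace $S_a\subset\F_2^I$ by
\[
(M_ax)_j=[(-1)^{a-1}d_0/p_j]\,x_j+\sum_{j'\ne j}[p_{j'}/p_j](x_j+x_{j'}),\qquad S_a=\{x:M_ax\in\iota(\cN)\}.
\]
They depend only on the parity of $a$, and $S_a$ contains $\one=(1,\dots,1)$. By quadratic reciprocity,
\begin{equation}\label{transpose}
M_0+M_1=\operatorname{diag}(t),\qquad M_a^{\mathsf T}=M_{a+1}+tt^{\mathsf T}.
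\end{equation}

A pair $x,y\in\F_2^I$ is \emph{spread} if $(x_j,y_j)$ takes each of its four possible values at least $\LL/100$ times on $I_1$, and also on $I_2$. An element $d$ of a good box is \emph{generic} if:
\begin{itemize}
\item[(G1)] $\iota$ is injective;
\item[(G2)] $S_0\cap S_1=\{0,\one\}$;
\item[(G3)] $|S_0|,|S_1|\le e^{3\eta\LL}$;
\item[(G4)] every pair $x,y\in S_0\cup S_1$ with $x,y,\one$ linearly independent is spread.
\end{itemize}

\begin{lemma}\label{generic}
All but $O(De^{-\eta\LL/3})$ fourth-power-free integers in $[-D,D]$ are generic elements of good boxes.
\end{lemma}

\begin{proof}
The number of $d$ divisible by a product of two large primes from the same interval, equal or not, is
\[
\ll D\sum_{D_0<p\le D}p^{-2}(1+pe^{-\LL})\ll D\LL e^{-\LL}.
\]
Every other $d$ lies in a box. For multiplicative $f$ with $0\le f(p^k)\le2$, we have by \cite[Theorem 01]{HT}
\begin{equation}\label{HR}
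\sum_{m\le x}f(m)\ll x\exp\Big(\sum_{p\le x}\frac{f(p)-1}p\Big).
\end{equation}
Let $\mathcal P$ be a set of primes up to $D$ with reciprocal sum $\Sigma+O(1)$, and let $\omega_{\mathcal P}$ count the prime factors in $\mathcal P$. Taking $f=2^{\omega_{\mathcal P}}$ shows that $\omega_{\mathcal P}(d)>2\Sigma$ for $O(De^{-\Sigma/3})$ integers $d$. Taking $f=(4/5)^{\omega_{\mathcal P}}$ shows that $\omega_{\mathcal P}(d)<\frac45\Sigma$ for $O(De^{-\Sigma/50})$ integers $d$. We use the first bound with $\Sigma=\eta\LL,\LL$, and the second with $\Sigma=\LL/8,\LL/4,(1-\eta)\LL/2$. Apart from $O(De^{-\eta\LL/3})$ exceptions, $d$ then lies in a good box and has $t_j=1$ for at least $\LL/4$ indices $j$.

For (G1), fix $d_0$ and $\nu\in\cN\setminus\{1\}$, and put $x=D/|d_0|$. In a good box $|d_0|\le(2D_0^s)^3\le\sqrt D$. The quadratic character $\chi$ of $\Q(\sqrt\nu)$ has conductor at most $8D_0^s$, so
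\[
\sum_{p\le x}\frac{\chi(p)}p=\log L\Big(1+\frac1{\log x},\chi\Big)+O(1)\le\log\log(8D_0^s)+O(1)\le2\eta\LL.
\]
By \eqref{HR}, only $O(xe^{-\LL/2+\eta\LL})$ integers up to $x$ have $\chi(p)=1$ for all their prime factors. We sum over the $O(e^{2\eta\LL})$ choices of $\nu$ and use $\sum1/|d_0|\ll e^{\eta\LL}$. Thus (G1) fails for $O(De^{-\LL/3})$ integers.

Now fix a good box. For coefficients bounded by $1$ and supported on odd square-free integers, \cite[Lemma 15]{FK} implies
\[
\sum_{m\le T}\sum_{m'\le T'}\alpha_m\beta_{m'}\Big(\frac m{m'}\Big)\ll TT'\min(T,T')^{-1/32}.
\]
Take a non-empty product of symbols $(p_{j'}/p_j)$ with $j<j'$, and multiply it by the indicator function of a given value of $\iota$. Fixing all but two primes, we see that its mean over $\cB$ is $O(D_0^{-1/40})$. By Fourier inversion, we may therefore treat the $[p_{j'}/p_j]$ with $j<j'$ as independent uniform bits, independent of $\iota$. The error in total variation is at most $e^{O(\LL^2)}D_0^{-1/40}\ll e^{-\LL}$.

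Fix $\iota$, with $t_j=1$ for at least $\LL/4$ indices. Then each $M_a$ is a fixed matrix plus $\Theta$, where $\Theta$ is uniformly distributed among the symmetric matrices with $\Theta\one=0$. These are the symmetric bilinear forms on $\F_2^I/\langle\one\rangle$. If $x\ne0,\one$, then $\Theta x$ is uniformly distributed on $2^{n-1}$ values. If $x,y,\one$ are independent, then $(\Theta x,\Theta y)$ is uniformly distributed on $2^{2n-3}$ values. In these two cases,
\[
\Pr(x\in S_a)\ll2^{s-n},\qquad\Pr(x\in S_a,\ y\in S_b)\ll4^{s-n}.
\]
The first bound gives $\E|S_a|\ll2^s$, so (G3) fails with probability $O(e^{-\eta\LL})$. By \eqref{transpose}, any $x\in S_0\cap S_1$ has $(t_jx_j)_j\in\iota(\cN)$. There are $O(2^{s+n-\LL/4})$ such vectors, so (G2) fails with probability $O(4^s2^{-\LL/4})$. Finally, by Chernoff's bound, the number of pairs that are not spread is at most
\[
8\cdot4^n\,2^{\LL/100}(7/8)^{\LL/10}\ll4^ne^{-\LL/200}.
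\]
So (G4) fails with probability $O(4^se^{-\LL/200})$. All three probabilities are $O(e^{-\eta\LL})$, and we sum over the good boxes.
\end{proof}

\section{Properties of the bilinear form $B_d$}\label{s:form}

\subsection{Frames and the Magnus expansion}

Let $G$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified at all primes $p>2D$. Its continuous homomorphisms to $\F_2$ are the Kummer characters $[\nu]$ of the fields $\Q(\sqrt\nu)$, where $\nu$ has no prime factor above $2D$.

For each prime $p\le2D$, choose a decomposition group $G_p$. For odd $p$, choose a topological generator $\tau_p$ of its inertia group and a Frobenius element $\sigma_p\in G_p$. Choose $\gamma,\tau_2,\sigma_2\in G_2$ dual to $[-1],[2],[5]$. Then $[\nu](\tau_p)$ is the parity of the exponent of $p$ in $\nu$, for every $p$. For distinct odd primes $p,\ell$, we have
\begin{equation}\label{symbols}
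[p](\gamma)=[-1/p],\qquad[p](\sigma_2)=[2/p],\qquad[p](\sigma_\ell)=[p/\ell]=[\ell^*/p],
\end{equation}
where $\ell^*=(-1)^{(\ell-1)/2}\ell$. No non-zero $[\nu]$ vanishes on $\mathcal X=\{\gamma\}\cup\{\tau_p:p\le2D\}$. So $\mathcal X$ generates $G$, by Burnside's basis theorem.

Let $\fF$ be the free pro-$2$ group on the symbols in $\mathcal X$. Choose a lift of each $\sigma_p$ under the surjection $\fF\to G$, and denote it again by $\sigma_p$. We call the collection of all these choices a \emph{frame}. Functions on $G$ are also viewed as functions on $\fF$.

The ring $\Z_2[[\fF]]$ is the ring of non-commutative power series in the elements $x-1$, $x\in\mathcal X$ (see \cite{Ko,Mor}). Thus each $g\in\fF$ has an expansion
\[
g-1=\sum_{N\ge1}\ \sum_{x_1,\dots,x_N\in\mathcal X}\mu(x_1,\dots,x_N;g)\,(x_1-1)\cdots(x_N-1),\qquad\mu\in\Z_2.
\]
A continuous cocycle $c$ of $\fF$ with values in a pro-$2$ module can be prescribed freely on $\mathcal X$. The map $g-1\mapsto c(g)$ extends to a module homomorphism on the augmentation ideal, so
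\begin{equation}\label{magnus}
c(g)=\sum_{N\ge1}\ \sum_{x_1,\dots,x_N\in\mathcal X}\mu(x_1,\dots,x_N;g)\,(x_1-1)\cdots(x_{N-1}-1)\,c(x_N).
\end{equation}

\subsection{The Tate module}

Put $\cO=\Z_2[i]$, $V=\Q_2(i)$ and $\lambda=1+i$. Normalize the valuation on $V$ by $\ord\lambda=1$. The $\Q_2$-bilinear form $\langle z,z'\rangle=\operatorname{Im}(zz')$ satisfies
\begin{equation}\label{pairing}
\langle z,z'\rangle\in2^k\Z_2\ \text{ if }\ord(zz')\ge2k,\qquad\langle z,z'\rangle\in2^k\Z_2^\times\ \text{ if }\ord(zz')=2k+1.
\end{equation}

Fix a frame and a good box $\cB$, and let $d\in\cB$. Using complex multiplication, identify $T_2(E_1)$ with $\cO$, and let $\rho_1$ be the Galois action. Fix fourth roots of $d_0$ and of all large primes, and put $\epsilon_\nu(g)=g(\nu^{1/4})/\nu^{1/4}$. The curves $E_d$ and $E_1$ are isomorphic over $\Q(d^{1/4})$. With a suitable identification of $\operatorname{End}(E_1)$ with $\Z[i]$, the module $T_2(E_d)$ is therefore $\cO$ with the action
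\[
\rho_d=\epsilon_{d_0}\epsilon_{p_1}\cdots\epsilon_{p_n}\rho_1.
\]
Each $\rho_d(g)$ is $\cO$-linear or antilinear. It therefore preserves each $\lambda^a\cO$ and acts trivially on $\lambda^a\cO/\lambda^{a+1}\cO=\F_2$. Hence $\rho_d$ has pro-$2$ image. It is unramified outside $2d$, so it factors through $G$. We have $\rho_d(\tau_{p_j})=\epsilon_{p_j}(\tau_{p_j})=\pm i$.

For even $a$, the module $\lambda^a\cO/\lambda^{a+2}\cO$ is $E_d[2]$. For odd $a$, it is the $2$-torsion of the isogenous curve $y^2=x^3+4dx$. The corresponding fields are $\Q(\sqrt d)$ and $\Q(\sqrt{-d})$. Consequently
\begin{equation}\label{graded}
\rho_d(g)-1:\ \lambda^a\cO/\lambda^{a+1}\cO\longrightarrow\lambda^{a+1}\cO/\lambda^{a+2}\cO\quad\text{is multiplication by }[(-1)^ad](g).
\end{equation}

\subsection{Definition of the form}

Put $Y_2=\{\gamma,\tau_2,\sigma_2\}$, and $Y_\ell=\{\tau_\ell,\sigma_\ell\}$ for odd primes $\ell\mid d_0$. We use the index sets
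\[
Y=\bigsqcup_{\ell\mid2d_0}Y_\ell,\qquad A=\{\gamma\}\sqcup\{\tau_\ell:\ell\mid2d_0\}\sqcup I,
\]
which do not depend on $d\in\cB$. A letter $j\in I\subset A$ stands for the generator $\tau_{p_j}$. For $x\in A$, put $\Delta_x=\rho_d(x)-1$. For $j\in I$, the map $\Delta_j$ is multiplication by $\pm i-1$, so it raises valuations by exactly $1$.

Let $U=V^A$. For $u\in U$, let $c_u:\fF\to V$ be the cocycle for $\rho_d$ that takes the value $u_x$ at $x\in A$ and vanishes on the other generators. Define
\[
R_g(u)=c_u(g)\quad(g\in Y),\qquad R_j(u)=c_u(\sigma_{p_j})-(\rho_d(\sigma_{p_j})-1)\Delta_j^{-1}u_j\quad(j\in I).
\]
Let $U'$ be the space of $v\in V^{Y\sqcup I}$ such that
\[
\sum_{g\in Y_\ell}\langle v_g,(\rho_d(g)-1)z\rangle=0\qquad\text{for all }z\in V\text{ and all }\ell\mid2d_0.
\]
Counting dimensions over $\Q_2$, we have $\dim U'\ge2(2s+3+n)-2(s+1)=\dim U$. We define
\[
B_d:U'\times U\to\Q_2,\qquad B_d(v,u)=\sum_{\alpha\in Y\sqcup I}\langle v_\alpha,R_\alpha(u)\rangle.
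\]
Let $K\subset U$ and $K'\subset U'$ be its two kernels.

\begin{lemma}\label{kernel}
If $r_2(E_d)\ge2$, then $\dim K'\ge\dim K\ge3$.
\end{lemma}

\begin{proof}
The subspace $(\varprojlim\operatorname{Sel}_{2^k}(E_d))\otimes\Q_2$ of $H^1(\Q,V)$ has dimension $r_2(E_d)$. Its image in $H^1(\Q_p,V)$ lies in $E_d(\Q_p)\widehat\otimes\Q_2$, which is zero for odd $p$ and a line for $p=2$. So some non-zero class is trivial at every finite prime. The coboundaries form a plane, since $\Delta_1$ is invertible. Hence the cocycles that are coboundaries locally at every finite prime form a space of dimension at least $3$.

Let $c$ be such a cocycle. The homomorphism $g\mapsto(c(g),\rho_d(g))$ has pro-$2$ image and is unramified outside $2d$. So $c$ factors through $G$, and $c=c_u$ for a unique $u$. If $c(g)=(\rho_d(g)-1)z$ on $G_{p_j}$, then $\Delta_j^{-1}u_j=z$ and $R_j(u)=0$. The terms of $B_d(v,u)$ indexed by $Y_\ell$ sum to zero, by the definition of $U'$. Thus $u\in K$, and $\dim K\ge3$. Finally, $\dim K'-\dim K=\dim U'-\dim U\ge0$.
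\end{proof}

\subsection{Leading terms of kernel vectors}

Let $U_a\subset U$ and $U'_a\subset U'$ be the lattices of vectors with all coordinates in $\lambda^a\cO$. For $u$ in one of these lattices, $\bar u$ denotes its reduction modulo $\lambda^{a+1}$, and $\bar u_I\in\F_2^I$ is the part of $\bar u$ indexed by $I$.

Let $u\in U_a$. Modulo $\lambda^{a+1}$, the cocycle $c_u$ is a homomorphism $\fF\to\F_2$ that vanishes on the generators outside $A$. It therefore equals $[\nu\prod_jp_j^{x_j}]$, with $x=\bar u_I$ and $\nu\in\cN$. The map $\bar u\mapsto(\nu,x)$ is an isomorphism $\F_2^A\to\cN\times\F_2^I$. All $R_\alpha(u)$ lie in $\lambda^a\cO$. Applying \eqref{graded} to $\Delta_j^{-1}u_j\in\lambda^{a-1}\cO$, we find
\begin{equation}\label{leading}
R_j(u)\bmod\lambda^{a+1}=\Big[\nu\prod_{j'}p_{j'}^{x_{j'}}\Big](\sigma_{p_j})+x_j[(-1)^{a-1}d](\sigma_{p_j})=(M_ax+\iota(\nu))_j.
\end{equation}
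Here the two terms $x_j[p_j](\sigma_{p_j})$ have cancelled. Together with (G1), this gives the following.

\begin{lemma}\label{right}
Let $d$ be generic, and let $u\in U_a$ satisfy $\ord R_j(u)>a$ for all $j\in I$. Then $\bar u_I\in S_a$, and $\bar u_I=0$ only if $\bar u=0$.\qed
\end{lemma}

\begin{lemma}\label{spread}
Let $d$ be generic, with $r_2(E_d)\ge2$. Then there are $a,b\in\{0,1\}$, $u\in K\cap U_a$ and $v\in K'\cap U'_b$ such that the pair $\bar u_I,\bar v_I$ is spread.
\end{lemma}

\begin{proof}
Put $\bar K_a=\{\bar u_I:u\in K\cap U_a\}$, and define $\bar K'_b$ likewise. Since $U_2=2U_0$, Lemma \ref{right} gives $\bar K_a\subset S_a$ and $\dim\bar K_0+\dim\bar K_1=\dim K\ge3$. So some $\bar K_a$ contains a vector $x\ne0,\one$.

Let $v\in K'\cap U'_b$ and $y=\bar v_I$. Reduce the equation $B_d(v,U_{1-b})=0$ modulo $2$. By \eqref{pairing} and \eqref{leading},
\begin{equation}\label{left}
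\sum_{g\in Y}\bar v_g\Big[\nu\prod_jp_j^{x'_j}\Big](g)+y\cdot(M_{1-b}x'+\iota(\nu))=0\qquad(\nu\in\cN,\ x'\in\F_2^I).
\end{equation}
Put $2^*=2$ and $\nu_v=(-1)^{\bar v_\gamma}\prod_{\ell\mid2d_0}(\ell^*)^{\bar v_{\sigma_\ell}}\in\cN$. Taking $\nu=1$ in \eqref{left}, and using \eqref{transpose} and \eqref{symbols}, we obtain
\begin{equation}\label{left2}
M_by+(t\cdot y)\,t=\iota(\nu_v).
\end{equation}
Thus $y\in S_b$. If $y=0$, then $\nu_v=1$ by (G1), so $\bar v_\gamma$ and all $\bar v_{\sigma_\ell}$ vanish. Then \eqref{left} with $\nu=\ell$ and $x'=0$ gives $\bar v_{\tau_\ell}=0$, so $\bar v=0$. It follows that $\dim\bar K'_0+\dim\bar K'_1=\dim K'\ge3$.

We claim that $\one$ does not lie in both $\bar K'_0$ and $\bar K'_1$. Otherwise, let $v,v'$ be the corresponding vectors, and put $\omega_g=\bar v_g+\bar v'_g$. Adding the two equations \eqref{left2} gives $t=\iota(\nu_v\nu_{v'})$. Hence $\nu_v\nu_{v'}=-1$, which means that $\omega_\gamma=1$ and all $\omega_{\sigma_\ell}=0$. Adding the two equations \eqref{left} with $\nu=-1$ and $x'=0$ now gives $\omega_\gamma=0$, a contradiction.

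Suppose that $\bar K'_0$ and $\bar K'_1$ both lie in the plane spanned by $x$ and $\one$. Then one of them is this plane. The other is non-zero and does not contain $\one$, so it contains $x$ or $x+\one$. Hence $x\in S_0\cap S_1$, contrary to (G2). So some $y\in\bar K'_0\cup\bar K'_1$ is independent of $x$ and $\one$, and (G4) applies.
\end{proof}

\section{Proof of the main theorems}\label{s:main}

A \emph{selection} $J$ in a good box consists of an index $j_0\in I_1$, a set $\{j_1,\dots,j_m\}\subset I_1\setminus\{j_0\}$ with $1\le m\le\LL/100$, and an index $j_*\in I_2$. We also write $J$ for the set of these $m+2$ indices. Given a frame, we define the symmetrized Milnor invariant
\[
\Phi_J(d)=\sum\mu(\tau_{q_1},\dots,\tau_{q_m},\tau_{p_{j_0}};\sigma_{p_{j_*}})\bmod2,
\]
where $(q_1,\dots,q_m)$ runs over the $m!$ orderings of $p_{j_1},\dots,p_{j_m}$. A function on $\cB$ is \emph{$J$-split} if it has the form $\prod_{j\in J}f_j$, where $|f_j|\le1$ and $f_j$ does not depend on $p_j$. A product of $J$-split functions is $J$-split.

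\begin{proposition}\label{uniform}
Let $D$ be large. For each good box $\cB$ there is a frame such that, for all selections $J$ and all $J$-split functions $f$,
\[
\Big|\sum_{d\in\cB}(-1)^{\Phi_J(d)}f(d)\Big|\le e^{-\LL^4}|\cB|.
\]
\end{proposition}

\begin{proposition}\label{moment}
Under \textup{(R)} or \textup{(M)}, we have $\sum_{d\in\cF^*(D)}r(E_d)^2\ll D(\log D)^\delta$.
\end{proposition}

We first deduce the results of the introduction from these two propositions.

\begin{proof}[Proof of Theorem \ref{selmer}]
Fix a good box $\cB$, a frame as in Proposition \ref{uniform}, and $a,b\in\{0,1\}$. The form $B_d$ takes values in $\Z_2$ on $U'_b\times U_a$. Let $\mathcal E_k$ be the set of generic $d\in\cB$ for which there are $u\in U_a$ and $v\in U'_b$ such that
\begin{equation}\label{Ek}
\bar u_I,\bar v_I\text{ is spread},\qquad B_d(U'_b,u)\subset2^k\Z_2,\qquad B_d(v,U_a)\subset2^k\Z_2.
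\end{equation}
These sets decrease with $k$. Put $k_0=\lfloor\LL/200\rfloor$. By Lemmas \ref{generic} and \ref{spread}, and since $\eta/3>3\delta$, it suffices to prove that
\begin{equation}\label{goal}
|\mathcal E_{k_0}|\ll e^{-\eta\LL}|\cB|.
\end{equation}

\emph{Step 1: the approximate kernels.} Let $h_k(d)$ be the order of the image in $U_a/2U_a$ of the group $\{u\in U_a:B_d(U'_b,u)\subset2^k\Z_2\}$. It is a power of $2$, and it is non-increasing in $k$. We claim that if $u,v$ satisfy \eqref{Ek}, then
\begin{equation}\label{drop}
B_d(v,u)\notin2^{k+1}\Z_2\quad\Longrightarrow\quad h_{k+1}(d)\le\tfrac12h_k(d).
\end{equation}
Indeed, if $h_{k+1}=h_k$, then $u=u'+2u''$ with $u',u''\in U_a$ and $B_d(U'_b,u')\subset2^{k+1}\Z_2$. Then $B_d(v,u)\in2^{k+1}\Z_2$, by \eqref{Ek}.

Next, let $d$ be generic and let $u\in U_a$ satisfy $B_d(U'_b,u)\subset4\Z_2$. Testing against vectors supported on one index $j\in I$, we get $\ord R_j(u)\ge4-b\ge a+2$ from \eqref{pairing}. We apply Lemma \ref{right} at level $a$, and at level $a+1$ when $\bar u=0$. This gives
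\begin{equation}\label{start}
h_2(d)\le|S_0||S_1|\le e^{6\eta\LL}.
\end{equation}

\emph{Step 2: classes.} The \emph{type} of $d\in\cB$ is the list of the values $\epsilon_{p_j}(g)$ for $g\in Y$, the values $\epsilon_{p_j}(\tau_{p_j})$, and the symbols $[p_{j'}/p_j]$. There are $e^{O(\LL^2)}$ types. The type determines the maps $\Delta_x$ and the space $U'$. Since $\epsilon_p(g)^2=(-1)^{[p](g)}$, it also determines $\iota$ by \eqref{symbols}, and hence whether $d$ is generic.

Let $2\le k<k_0$. A \emph{$k$-class} is the set of $d\in\cB$ with a given type and a given form $B_d\bmod2^k$ on $U'_b\times U_a$. There are $e^{O(\LL^3)}$ such classes. The function $h_k$ is constant on each of them, and $\mathcal E_k$ is a union of $k$-classes. Fix a $k$-class $\mathcal C\subset\mathcal E_k$, and fix $u,v$ that satisfy \eqref{Ek} on $\mathcal C$. Let $\mathbf e$ be the standard character of $\Q_2/\Z_2$. We shall show that
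\begin{equation}\label{digit}
\Big|\sum_{d\in\mathcal C}\mathbf e\big(B_d(v,u)/2^{k+1}\big)\Big|\le e^{-\LL^4}|\cB|.
\end{equation}

\emph{Step 3: the next digit.} Put $m=2k+1-a-b$, so that $3\le m\le\LL/100$. Since $\bar u_I,\bar v_I$ is spread, there is a selection $J$ with
\[
(\bar u_j,\bar v_j)=\begin{cases}(1,0),&j=j_0,\\(0,0),&j=j_1,\dots,j_m,\\(0,1),&j=j_*.\end{cases}
\]
Put $g_\alpha=\alpha$ for $\alpha\in Y$ and $g_\alpha=\sigma_{p_\alpha}$ for $\alpha\in I$. The generators outside $A$ act trivially under $\rho_d$. So for $v'\in U'_b$ and $u'\in U_a$, formula \eqref{magnus} gives
\begin{multline}\label{series}
B_d(v',u')=\sum_{\alpha\in Y\sqcup I}\ \sum_{N\ge1}\ \sum_{x_1,\dots,x_N\in A}\mu(x_1,\dots,x_N;g_\alpha)\\
\times\big\langle v'_\alpha,\ \Delta_{x_1}\cdots\Delta_{x_{N-1}}(u'_{x_N}-\Delta_{x_N}\Delta_\alpha^{-1}u'_\alpha)\big\rangle,
\end{multline}
where the term containing $u'_\alpha$ is omitted if $\alpha\in Y$. We freeze the maps $\Delta_x$ at their values on $\mathcal C$. The right side then defines a form $\widetilde B_d$ for every $d\in\cB$, which equals $B_d$ whenever $d$ has the type of $\mathcal C$. In each term the bracket is now a constant in $\Z_2$. The coefficient $\mu$ depends only on those $p_j$ for which $j$ occurs among $\alpha,x_1,\dots,x_N$.

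Call a term \emph{full} if every $j\in J$ occurs there. The terms that are not full add up to $\sum_{j\in J}B_d^{(j)}$, where the form $B_d^{(j)}$ does not depend on $p_j$. A full term has $N\ge m+1$. The product of the two entries of its bracket therefore has valuation at least $b+(N-1)+a\ge2k+1$. By \eqref{pairing},
\begin{equation}\label{low}
\widetilde B_d\equiv\sum_{j\in J}B_d^{(j)}\pmod{2^k}\qquad\text{on }U'_b\times U_a.
\end{equation}

Now take $(v',u')=(v,u)$. A full term vanishes modulo $2^{k+1}$ unless this valuation is exactly $2k+1$. In that case $N=m+1$, so $\alpha,x_1,\dots,x_N$ is an ordering of $J$. Also $\bar v_\alpha=1$, so $\alpha=j_*$. Since $\bar u_{j_*}=0$, we then need $\bar u_{x_N}=1$, so $x_N=j_0$. Conversely, each of these $m!$ terms has valuation exactly $2k+1$, so its bracket lies in $2^k\Z_2^\times$. Hence
\begin{equation}\label{top}
\widetilde B_d(v,u)\equiv2^k\Phi_J(d)+\sum_{j\in J}B_d^{(j)}(v,u)\pmod{2^{k+1}}.
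\end{equation}

The indicator function of a type is a product of functions of at most two primes, so it is $J$-split. We detect the value of $\widetilde B_d\bmod2^k$ by the characters of the finite group of bilinear forms modulo $2^k$. By \eqref{low}, the indicator function of $\mathcal C$ is then an average of $J$-split functions. By \eqref{top}, $\mathbf e(\widetilde B_d(v,u)/2^{k+1})$ is $(-1)^{\Phi_J(d)}$ times a $J$-split function. Thus Proposition \ref{uniform} gives \eqref{digit}.

\emph{Step 4: iteration.} The summands in \eqref{digit} are $\pm1$. So \eqref{drop} applies to at least $\frac12|\mathcal C|-e^{-\LL^4}|\cB|$ elements of $\mathcal C$. Summing over the classes, and using \eqref{start} for the error, we obtain
\[
\sum_{d\in\mathcal E_{k+1}}h_{k+1}(d)\le\frac34\sum_{d\in\mathcal E_k}h_k(d)+O(e^{-\LL}|\cB|)\qquad(2\le k<k_0).
\]
Hence $|\mathcal E_{k_0}|\ll((3/4)^{\LL/200}e^{6\eta\LL}+e^{-\LL})|\cB|$. Since $\frac1{200}\log\frac43>14\eta$, this proves \eqref{goal}.
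\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first count root numbers. Write $d\in\cF$ as $d=fd_1$, with $f>0$ squarefull and $d_1$ square-free and coprime to $f$. By \cite[Lemma 3.1]{DDFW}, $W(E_d)$ is the product of a sign that depends only on $f$ and the sign of $d$, and the function equal to $1$ for $d\equiv1,3,11,13$ and to $-1$ for $d\equiv5,7,9,15\pmod{16}$. This function has mean zero. By M\"obius inversion, the sum over $d_1$ of a given sign with $|d_1|\le D/f$ is $O(D^\varepsilon\sqrt{D/f})$. Summing over $f$ gives
\begin{equation}\label{signs}
\sum_{d\in\cF,\ 0<\pm d\le D}W(E_d)\ll D^{2/3}.
\end{equation}
In particular, $\cF^*$ has positive density among the integers of each sign.

If $r_2(E_d)\le1$, then $r(E_d)=\frac12(1-W(E_d))$ by \eqref{converse}. So Theorem \ref{selmer}, Proposition \ref{moment} and the Cauchy--Schwarz inequality give
\[
\sum_{d\in\cF^*(D)}\Big|r(E_d)-\frac{1-W(E_d)}2\Big|\le\sum_{\substack{d\in\cF^*(D)\\r_2(E_d)\ge2}}r(E_d)\ll\frac D{(\log D)^\delta}.
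\]
By \eqref{signs}, the sum of $r(E_d)-r^*$ over $d\in\cF^*$ with $0<\pm d\le x$ is therefore $O(x(\log2x)^{-\delta})$ for all $x\ge1$. The theorem follows by partial summation, since $\sum_{d\in\cF^*}w(d/D)\asymp D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By the theorem of Gross--Zagier and Kolyvagin, $\operatorname{rank}E(\Q)=r(E)$ whenever $r(E)\le1$. So the first assertion follows from Theorem \ref{selmer} and \eqref{converse}. Descent by $2$-isogeny gives $\operatorname{rank}E_d(\Q)\ll\omega(2d)$, where $\omega$ counts prime factors, and $\omega(2d)$ has mean square $O(\LL^2)$. This replaces Proposition \ref{moment} in the previous proof, and gives the second assertion. The third follows from $r(E_d)\ll\log D$.
\end{proof}

\section{Equidistribution of Milnor invariants}\label{s:milnor}

We quote three results. Here $F\ne\Q$ is a number field of degree $n_F$ and absolute discriminant $d_F$, and $c>0$ is an absolute constant.
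\begin{itemize}
\item[(i)] (Lagarias--Odlyzko \cite[Theorem 1.3]{LO}.) If $\log x\ge10n_F(\log d_F)^2$, then the number of prime ideals of norm at most $x$ is
\[
\pi_F(x)=\operatorname{Li}(x)+O\big(x^\beta+x\exp(-c\sqrt{(\log x)/n_F})\big).
\]
Here $\beta$ is the largest zero of $\zeta_F$ in $(\frac12,1)$, and $x^\beta$ is omitted if there is none.
\item[(ii)] (Stark \cite[Lemma 10]{St}.) Suppose that $F$ is reached from $\Q$ by a tower of normal extensions. Then any real zero $\beta\ge1-(16\log d_F)^{-1}$ of $\zeta_F$ is a zero of the zeta function of a quadratic subfield.
\item[(iii)] (Page, see \cite[Chapter 14]{Da}.) For $Z\ge3$, at most one quadratic field of conductor at most $Z$ has a real zero $\beta>1-c/\log Z$. We call it \emph{exceptional}.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{uniform}]
\emph{Step 1: removing $f$.} Fix a selection $J$, and write $\E$ for a uniform average. For each $0\le l\le m$, take two primes $q_l^0,q_l^1\in P_{j_l}$, and denote the whole tuple by $\mathbf q$. For $g\in\fF$, put
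\[
\Psi_{\mathbf q}(g)=\sum\mu(x_1,\dots,x_m,x_{m+1};g)\bmod2.
\]
Here $x_{m+1}$ runs over $\tau_{q_0^0},\tau_{q_0^1}$. The word $x_1,\dots,x_m$ runs over all ways of choosing one of $\tau_{q_l^0},\tau_{q_l^1}$ for each $1\le l\le m$ and ordering the chosen letters. Thus $\Psi_{\mathbf q}(\sigma_p)$ is the sum of $\Phi_J$ over the $2^{m+1}$ vertices of the cube $\mathbf q$, with $p_{j_*}=p$.

Fix the coordinates outside $J$, on which $\Phi_J$ does not depend. We apply the Cauchy--Schwarz inequality $m+1$ times. The $l$th application doubles the variable $p_{j_l}$ and removes all copies of $f_{j_l}$. The copies of $f_{j_*}$ that remain do not depend on $p_{j_*}$. Therefore
\[
\big|\E_{d\in\cB}(-1)^{\Phi_J(d)}f(d)\big|^{2^{m+1}}\le\Omega_J:=\E_{\mathbf q}\Big|\E_{p\in P_{j_*}}(-1)^{\Psi_{\mathbf q}(\sigma_p)}\Big|.
\]
There are at most $n^22^n\le e^{2\LL}$ selections, and $2^{m+1}\le2e^{0.007\LL}$. So it suffices to construct a random frame for which the expectation of each $\Omega_J$ is $O(\exp(-e^{\LL/9}))$.

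\emph{Step 2: the random frame.} Start from any choice of the groups $G_p$ and the elements $\gamma,\tau_p,\sigma_p$ of $G$. For each odd $p$, conjugate $(G_p,\tau_p,\sigma_p)$ by an element $g_p\in G$, where the $g_p$ are independent and distributed by Haar measure. This determines a surjection $\fF\to G$, with kernel $\mathfrak N$. Then choose the lifts of the $\sigma_p$ independently, each by Haar measure on the relevant coset of $\mathfrak N$.

Put $Z=\exp(e^{0.26\LL})$. We discard the tuples $\mathbf q$ in which some $q_l^0$ equals $q_l^1$ or divides the conductor of the exceptional field. Their proportion is $\ll\LL\log Z/\min_l|P_{j_l}|\ll\exp(-e^{\LL/9})$. Fix one of the remaining tuples.

\emph{Step 3: a finite group.} Let $H$ be an elementary abelian $2$-group with basis $h_1,\dots,h_m$, and put $\Lambda=\F_2[H]$ and $\Gamma=\Lambda\rtimes H$. We have $(h_l-1)^2=0$, and the square-free monomials in the $h_l-1$ form a basis of $\Lambda$. Put
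\[
z_0=\prod_{l=1}^m(h_l-1)=\sum_{h\in H}h.
\]
The centre of $\Gamma$ has order $2$ and is generated by $z_0$. Since $\Gamma$ is a $2$-group, every non-trivial normal subgroup contains $z_0$. Let $\psi(z,h)\in\{\pm1\}$ be $-1$ raised to the coefficient of the basis vector $z_0$ in $z$. Then $\psi(z_0g)=-\psi(g)$ for $g\in\Gamma$.

Define a surjection $\theta:\fF\to\Gamma$ as follows. It sends $\tau_{q_0^0},\tau_{q_0^1}$ to $1\in\Lambda$, it sends $\tau_{q_l^0},\tau_{q_l^1}$ to $h_l\in H$ for $l\ge1$, and it kills the other generators. The $\Lambda$-component of $\theta$ is a cocycle, so \eqref{magnus} gives
\[
(-1)^{\Psi_{\mathbf q}}=\psi\circ\theta.
\]

Condition on the elements $g_q$ for the $2m+2$ primes $q$ in $\mathbf q$. The map $\theta$ factors through $G$ exactly when some homomorphism $G\to\Gamma$ takes the prescribed values on these $2m+2$ generators and kills the others. Conjugating the other generators does not affect this condition. So the conditioning determines whether $\theta$ factors through $G$, and it determines the resulting homomorphism.

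If $\theta$ does not factor through $G$, then $z_0\in\theta(\mathfrak N)$. By our choice of lifts, the signs $\psi(\theta(\sigma_p))$ for $p\in P_{j_*}$ are then independent and have mean $0$.

If $\theta$ does factor through $G$, then $\Gamma=\operatorname{Gal}(F_{\mathbf q}/\Q)$ for a field $F_{\mathbf q}$ unramified at all odd primes outside $\mathbf q$. By our choice of the $g_p$, the signs are again independent. Their means are $\psi^\natural(\mathrm{Frob}_p)$, where $\psi^\natural$ is the average of $\psi$ over conjugacy classes.

In both cases, the expected distance between the average of the signs and the average of their means is at most $|P_{j_*}|^{-1/2}$. It remains to show, in the second case, that
\begin{equation}\label{cheb}
\E_{p\in P_{j_*}}\psi^\natural(\mathrm{Frob}_p)\ll\exp(-e^{\LL/4}).
\end{equation}

\emph{Step 4: Frobenius elements.} The degree of $F_{\mathbf q}$ is too large for (i), so we pass to subfields. The function $\psi^\natural$ is a linear combination of the irreducible characters in which $z_0$ acts as $-1$, with coefficients bounded by $1$. A character $\varphi:\Lambda\to\{\pm1\}$ with $\varphi(z_0)=-1$ has trivial stabilizer in $H$, because $z_0\in(h-1)\Lambda$ for every $h\ne1$. By Clifford theory, the characters in question therefore have the form
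\[
\Ind_\Lambda^\Gamma\varphi=\Ind_{\ker\varphi}^\Gamma1-\Ind_\Lambda^\Gamma1.
\]
There are at most $2^{2^m}\le\exp(e^{\LL/100})$ of them. At $\mathrm{Frob}_p$, the two terms on the right count the primes of degree one above $p$ in subfields of $F_{\mathbf q}$ of degrees $2^{m+1}$ and $2^m$.

Let $F$ be one of these subfields. The usual bound for the different gives
\[
\log d_F\le n_F\Big(\log(2n_F)+\sum_{l}\log(q_l^0q_l^1)\Big)\le e^{0.26\LL}.
\]
Since $\Gamma$ is a $2$-group, $F$ is reached by a tower of quadratic extensions. Each quadratic subfield has conductor at most $Z$. It is ramified at some $q_l^0$, because the elements $\theta(\tau_{q_l^0})$ generate $\Gamma$. So it is not exceptional. By (ii) and (iii), $1-\beta\gg e^{-0.26\LL}$. For $\log x\ge\frac12e^{3\LL/4}$, (i) now gives
\[
\pi_F(x)=\operatorname{Li}(x)+O\big(x\exp(-e^{\LL/3})\big).
\]
Primes of degree greater than one contribute $O(n_F\sqrt x)$. We apply this at both ends of the interval that defines $P_{j_*}$, and to both subfields. The main terms cancel. Since $|P_{j_*}|\gg xe^{-2\LL}$, we obtain \eqref{cheb}.
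\end{proof}

\section{The second moment of the analytic rank}\label{s:moment}

\subsection{Proof of Proposition \ref{moment} under (R)}

We argue as in \cite{HB}. Put $X=D^{1/3}$. The conductor of $E_d$ is $O(D^2)$. So under (R), the explicit formula with the Fej\'er kernel \cite{Me} gives
\[
r(E_d)\ll1+\frac{|Q(d)|}{\log X},\qquad Q(d)=\sum_{2<p\le X}\frac{a_p(d)\log p}p\Big(1-\frac{\log p}{\log X}\Big),
\]
where $a_p(d)=-\sum_{x\bmod p}\big(\frac{x^3-dx}p\big)$. The function $a_p$ is defined on all integers, has period $p$ and mean zero, and is bounded by $2\sqrt p$. Hence $\sum_{|d|\le D}a_p(d)a_{p'}(d)\ll(pp')^{3/2}$ for $p\ne p'$, and
\[
\sum_{|d|\le D}Q(d)^2\ll D(\log X)^2+X^3.
\]
Thus $\sum_{d\in\cF^*(D)}r(E_d)^2\ll D$.\qed

\subsection{Proof of Proposition \ref{moment} under (M)}

We use a mollifier to count zeros, an idea that Kowalski and Michel \cite{KM} applied to analytic ranks. Write $L(s)=L(s,E_d)$. By \cite[Chapter 18]{IR}, $L(s)=\sum_\alpha\xi_d(\alpha)\N(\alpha)^{1/2-s}$, where $\alpha$ runs over the primary elements of $\Z[i]$ and $\xi_d(\alpha)=\overline{(d/\alpha)_4}\,\alpha/|\alpha|$. With $X=D^{1/3}$, and with $\mu$ now the M\"obius function, put
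\[
P(s)=\sum_{\N(\alpha)\le X}\mu(\alpha)\xi_d(\alpha)\N(\alpha)^{1/2-s}.
\]
For square-free $\alpha,\alpha'$, the map $d\mapsto\overline{(d/\alpha)_4}(d/\alpha')_4$ is a Dirichlet character modulo $\N(\alpha\alpha')$. It is principal only if $\alpha/\alpha'\in\Q$. Therefore
\[
\sum_{|d|\le D}|P(1+it)|^2\ll D(\log X)^3+X^3.
\]
Put
\[
Z_d=\LL+\log\Big(3+\int_{\mathbb R}\big(|L(1+it)|^\kappa+|P(1+it)|^2\big)e^{-|t|}\,dt\Big).
\]
The function $\log^2$ is concave on $[3,\infty)$, so (M) gives $\sum_{d\in\cF^*(D)}Z_d^2\ll D(\log D)^\delta$. It remains to prove that $r(E_d)\ll_\kappa Z_d$.

On the line $\re s=3$ we have $L,P\ll1$ and $LP-1\ll X^{-1}$. Let $1/\log D\le h\le1$, and consider the harmonic measure of the strip $1\le\re s\le3$ at the point $1+h+it_0$. It gives mass $h/2$ to the right edge, and it has density $O(h^{-1}e^{-|t-t_0|})$ on the left edge. Our three functions are entire and grow at most polynomially in the strip. By subharmonicity and the concavity of the logarithm, there is a constant $C_1=C_1(\kappa)\ge1$ such that
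\begin{gather}
\log|L(1+h+it_0)|,\ \log|P(1+h+it_0)|\le C_1(Z_d+|t_0|),\label{upper}\\
\log|L(1+h)P(1+h)-1|\le C_1Z_d-\tfrac h6\log D.\label{near}
\end{gather}

Take $h=12C_1Z_d/\log D$. If $h>\frac13$, then $r(E_d)\ll\log D\ll Z_d$. Otherwise \eqref{near} gives $|L(1+h)P(1+h)|\ge\frac12$, and so $\log|L(1+h)|\ge-O(Z_d)$ by \eqref{upper}. By \eqref{upper} and the functional equation, $\log|L(s)|\le O(Z_d+|\operatorname{Im}s|)$ on both lines $\re s=1\pm3h$. The maximum principle for $L(s)e^{(s-1)^2}$ then gives $\log|L(s)|\le O(Z_d)$ on the disc $|s-1-h|\le2h$. Jensen's formula on this disc yields $r(E_d)\log2\le O(Z_d)$.\qed

\section{Quartic Gauss sums at primes}\label{s:gauss}

For primary $c\in\Z[i]$, let $\chi_c=(\cdot/c)_4$ and $g_4(r,c)=\sum_{\alpha\bmod c}\chi_c(\alpha)e^{2\pi i\operatorname{Tr}(r\alpha/c)}$. The bound $\frac32$ in \cite{DDFW} is derived from the case $\ell=1$ of \cite[Conjecture 1.4]{DDFW}, applied uniformly in $r$. With $\Lambda$ the von Mangoldt function, that case includes the estimate
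\begin{equation}\label{conj}
\sum_{\substack{c\equiv1\bmod4\\\N(c)\le X}}\frac{g_4(r,c)}{|c|}\,\frac{\bar c}{|c|}\,\Lambda(c)\ll_\varepsilon\N(r)^\varepsilon X^{1/2+\varepsilon}.
\end{equation}
The next proposition has no effect on the bound $\frac{13}6$ of \cite{DDFW}.

\begin{proposition}
The estimate \eqref{conj} cannot hold for every $\varepsilon>0$ uniformly in $r\in\Z[i]\setminus\{0\}$.
\end{proposition}

\begin{proof}
Let $\varpi\equiv1\bmod4$ be a prime of degree one, and put $g(r,\varpi)=g_4(r,\varpi)/|\varpi|$. The evaluation of the quartic Jacobi sum \cite[Chapter 9, \S9]{IR} gives $g(1,\varpi)^2=-\varpi/|\varpi|$. Since $g(r,\varpi)=\bar\chi_\varpi(r)g(1,\varpi)$, it follows that
\[
g(r^3,\varpi)\,\bar\varpi/|\varpi|=-\overline{g(r,\varpi)}.
\]
Inert primes and higher prime powers contribute $O(\N(r)^\varepsilon X^{1/2+\varepsilon})$ to \eqref{conj}. From now on, let $X<\N(\varpi)\le2X$. If \eqref{conj} holds, then partial summation gives
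\begin{equation}\label{Hbound}
H(r,s):=\sum_\varpi g(r,\varpi)\N(\varpi)^{s-1/2}\ll(1+|s|)\N(r)^\varepsilon X^{\re s+\varepsilon}\qquad(1\le\re s\le2).
\end{equation}

Put $T=X^{1/2}$ and
\[
\Sigma=\sum_{h\in\Z[i]}e^{-\pi\N(h)/T}\Big|\sum_\varpi\chi_\varpi(h)\Big|^2.
\]
The terms in which $h$ is a fourth power show that $\Sigma\gg X^{17/8}(\log X)^{-2}$. Now expand the square. The terms with $\varpi=\varpi'$ contribute $O(XT)$. For $\varpi\ne\varpi'$, quartic reciprocity gives $\chi_\varpi(\varpi')=\chi_{\varpi'}(\varpi)$, and we have $\chi_{\varpi'}(-1)=1$. So Poisson summation gives
\[
\sum_h\chi_\varpi(h)\bar\chi_{\varpi'}(h)e^{-\pi\N(h)/T}=\frac T{|\varpi\varpi'|}\sum_{r\ne0}g(8r,\varpi)\overline{g(8r,\varpi')}\,e^{-\pi T\N(r)/\N(\varpi\varpi')}.
\]
The right side, summed over the pairs $\varpi=\varpi'$, is $O(X^2)$. Hence Mellin inversion gives
\[
\Sigma=\frac T{2\pi i}\int_{(1+3\varepsilon)}\Gamma(s)\sum_{r\ne0}\frac{H(8r,s)\overline{H(8r,\bar s)}}{(\pi T\N(r))^s}\,ds+O(X^2).
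\]
By \eqref{Hbound}, this is $O(X^{2+8\varepsilon})$. For small $\varepsilon$, this contradicts the lower bound.
\end{proof}

\end{document}
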